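\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\bfF}{\mathbb{F}}
\newcommand{\bfH}{\mathbb{H}}
\newcommand{\bfQ}{\mathbb{Q}}
\newcommand{\bfR}{\mathbb{R}}
\newcommand{\bfZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Isom}{\mathrm{Isom}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{remarkth}[definition]{Remark}
\newenvironment{remark}{\begin{remarkth}}{\hfill$\diamond$\end{remarkth}}
\newenvironment{mproof}{\textbf{Proof:}\,}{\hfill$\Box$\medskip}

\title{Discrete fields on hyperbolic 3-manifolds\\ and instability in permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

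\begin{document}
\maketitle

\begin{abstract}
  We show that no lattice in the isometry group of hyperbolic 3-space
  is stable in permutations, even if arbitrarily many points may be
  added to the set on which the permutations act.  This contrasts with
  the flexible stability of surface groups.  Actions are modeled as
  discrete fields on a mesh, with values in the groupoid of sets and
  bijections.  On a suitable finite cover, the flatness equations for
  such a field can be solved forward in time from any half of a system
  of boundary surfaces.  Combined with expansion, this prevents certain
  almost flat fields from being corrected.  The conclusion extends to
  arithmetic hyperbolic lattices of simplest type in every dimension
  $n \ge 3$.
\end{abstract}

\section{Introduction}

The question whether permutations that almost satisfy the relations of
a group must be close to an action of that group was studied by
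Glebsky and Rivera \cite{GR}, who answered it for finite groups and
related it to soficity.  Groups for which the answer is positive are
called \emph{stable in permutations}.  Arzhantseva and P\u{a}unescu
\cite{AP} then established stability for finitely generated abelian
groups, and Becker, Lubotzky and Thom \cite{BLT} for polycyclic
groups.  Becker and Lubotzky \cite{BL} found that property (T)
obstructs stability, and introduced the weaker notions of
\emph{flexible} and \emph{very flexible} stability, in which points
may be added to the underlying set.

The first positive result for cocompact hyperbolic lattices was
obtained by Lazarovich, Levit and Minsky \cite{LLM}: the fundamental
group of a closed orientable hyperbolic surface is flexibly stable.
Their proof repairs a branched cover of the surface by cutting and
pasting, and one is led to ask whether the same can be done in
dimension three.  For unitary matrices in place of permutations,
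Fournier-Facio and Willett \cite{FW} have recently shown that
3-manifold groups are indeed very flexibly stable.

In the opposite direction, Ioana \cite{Ioana} proved that $F_2 \times
\bfZ$ is not very flexibly stable in permutations, and deduced the
same for braid groups, among others.  Instability can be passed from a
group to an overgroup which virtually retracts onto it, or to an
extension with finitely generated kernel; the second method produces
the unstable hyperbolic groups of \cite{BL}.  Neither method carries
these examples to hyperbolic 3-manifolds.  Their groups do not contain
$F_2 \times \bfZ$, and their quotients by nontrivial finitely
generated normal subgroups are virtually cyclic (see \cite{AFW}).  As
far as we know, none of the three stability properties had been
decided for any lattice in $\Isom(\bfH^3)$.

Our purpose here is to decide all of them.  We prove that \emph{no
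lattice in $\Isom(\bfH^3)$, cocompact or not, is very flexibly stable
in permutations} (theorem~\ref{thm:main}).  Our terminology follows
Vankerschaver and Cantrijn \cite{VC}, who model a discrete field as a
groupoid morphism defined on a mesh.  We describe actions
in a similar way, and we treat the
relations on the faces as difference equations in time.  The main new
step is the construction of a mesh on which these equations are highly
redundant; it relies on theorems of Agol, Wise, Herrmann and Kielak.
The redundancy makes up for the missing central element in Ioana's
argument, whose permutations we use.  The paper ends with some
examples, including lattices in higher dimensions.

\section{Almost actions and discrete fields} \label{sec:prelim}

This section fixes the terminology and collects the results from the
literature on which the proof rests.  A general reference for the
3-manifold theory is \cite{AFW}.

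\subsection{Stability in permutations}

An \emph{almost action} of a finitely generated group $\Gamma$ is a
sequence of maps $\sigma_n : \Gamma \to \mathrm{Sym}(X_n)$, with $X_n$
finite, such that for all $g, h \in \Gamma$ the permutations
$\sigma_n(gh)$ and $\sigma_n(g)\sigma_n(h)$ differ at $o(|X_n|)$
points.

\begin{definition}
  The group $\Gamma$ is \emph{very flexibly stable} if, for each
  almost action, there are finite sets $Y_n \supset X_n$ and actions
  $\tau_n$ of $\Gamma$ on $Y_n$ such that, for each $g \in \Gamma$,
  \[
    |\{ x \in X_n : \tau_n(g)x \ne \sigma_n(g)x \}| = o(|X_n|).
  \]
  It is \emph{flexibly stable} if one can take $|Y_n| =
  (1+o(1))|X_n|$, and \emph{stable} if one can take $Y_n = X_n$.
\end{definition}

\subsection{Discrete fields}

By a \emph{mesh} we mean a finite connected cell complex $K$ with
polygonal faces.  A \emph{field} $\tau$ on $K$ assigns a finite set
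$Y_v$ to each vertex $v$, and a bijection $\tau(e) : Y_v \to Y_{v'}$
to each oriented edge $e$ from $v$ to $v'$, with $\tau(e^{-1}) =
\tau(e)^{-1}$.  Composition defines $\tau(\gamma)$ for each edge path
$\gamma$.  The field is \emph{flat} if the boundary of each face is
sent to an identity map.  In that case $\tau(\gamma)$ depends only on
the homotopy class of $\gamma$ relative to its endpoints, so that
$\tau$ is a morphism from the fundamental groupoid of $K$ to the
groupoid of sets and bijections.  Flat fields are the analogue of the
discrete fields of \cite{VC}.

A sequence of fields $\sigma_n$ with all fibres equal to $X_n$ is
\emph{almost flat} if the boundary of each face moves $o(|X_n|)$
points.  A \emph{correction} of it is a sequence of flat fields
$\tau_n$, whose fibres contain $X_n$, such that $\tau_n(e)$ and
$\sigma_n(e)$ differ at $o(|X_n|)$ points of $X_n$ for each edge $e$.

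\begin{prop} \label{prop:transfer}
  The group $\pi_1(K)$ is very flexibly stable if and only if each
  almost flat sequence on $K$ has a correction.  If a finitely
  presented group is very flexibly stable, then so are its subgroups
  of finite index and its retracts.
\end{prop}
\begin{mproof}
These facts are standard (compare \cite{Ioana}).  Identify the fibres
of an almost flat sequence along a spanning tree, and choose an edge
loop for each element of $\pi_1(K)$.  This gives an almost action,
since two homotopic loops differ by a fixed number of faces.  A nearby
action defines a correction which is trivial on the tree.  Conversely,
an almost action defines an almost flat sequence which is trivial on
the tree, and the holonomy of a correction is a nearby action.

Let $K' \to K$ be a finite covering.  An almost flat sequence on $K'$
gives one on $K$, whose fibre at $v$ is the disjoint union of the
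fibres at the vertices over $v$.  The pullback to $K'$ of a correction
of the latter is a correction of the former.  Finally, an almost
action of a retract can be composed with the retraction, corrected,
and restricted again.
\end{mproof}

\subsection{Three-manifolds, Novikov homology and expanders}

We will need Agol's class of \emph{residually finite rationally
solvable} (RFRS) groups \cite{Agol08}.  It is closed under taking
subgroups, and otherwise enters only through the next two theorems.

\begin{theorem}[Agol \cite{Agol08, Agol13}, Wise \cite{Wise}; see
  \cite{AFW}] \label{thm:AW}
  Each lattice in $\Isom(\bfH^3)$ has a torsion-free,
  orientation-preserving subgroup of finite index which is RFRS and
  maps onto the free group $F_2$.
\end{theorem}

For a homomorphism $\phi : H \to \bfR$, the \emph{Novikov ring}
$\widehat{\bfQ H}$ consists of the formal sums $\sum a_g g$, $a_g \in
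\bfQ$, which have, for each $r \in \bfR$, only finitely many nonzero
terms with $\phi(g) > r$.

\begin{theorem}[Kielak {\cite[Thm.~5.2]{Kielak}}] \label{thm:Kielak}
  Let $G$ be a finitely generated RFRS group, and let $C_\ast$ be a
  finite complex of finitely generated free $\bfQ G$-modules whose
  $\ell^2$-Betti numbers vanish.  Then there are a subgroup $H$ of
  finite index and a nonempty open subset of $H^1(H;\bfR)$, invariant
  under nonzero scalars, such that $\widehat{\bfQ H} \otimes_{\bfQ H}
  C_\ast$ is acyclic for each $\phi$ in this subset.
\end{theorem}

In particular, $\phi$ may be chosen with integer values.

The \emph{complexity} $\chi_-(S)$ of a compact orientable surface is
the sum of $\max(0,-\chi)$ over its components.  The following is a
special case of the characterization of taut sutured manifolds in
\cite{Herrmann}.

\begin{theorem}[Herrmann] \label{thm:Herrmann}
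  Let $N$ be a compact, connected, oriented, irreducible 3-manifold
  with infinite fundamental group and incompressible boundary.  Divide
  the components of $\partial N$ into three sets $R_-$, $R_+$ and $T$,
  where $T$ consists of tori and $\chi(R_-) = \chi(R_+)$.  Assume that
  $R_-$ and $R_+$ have least complexity among the embedded surfaces
  representing their classes in $H_2(N,T;\bfZ)$.  Then all
  $\ell^2$-Betti numbers of the pair $(N,R_-)$ vanish.
\end{theorem}

Lastly, the matrices
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely
generate a subgroup of finite index in $SL_2(\bfZ)$.  For an odd prime
$q$, let $\calG_q$ be the Cayley graph of $SL_2(\bfF_q)$ with respect
to them.  The girth of $\calG_q$ tends to infinity with $q$, and by
Selberg's theorem these graphs form a family of expanders (see
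\cite{Lubotzky}).

\section{The mesh.  Cuts and the time function} \label{sec:mesh}

From now on $\Gamma$ is a fixed lattice in $\Isom(\bfH^3)$.  We also
fix an integer $d \ge 2$, whose value will be specified in
section~\ref{sec:sigma}.

\subsection{Overview}

The mesh will be a cell decomposition of a finite cover of
$\Gamma\backslash\bfH^3$, equipped with two further structures.

\begin{enumerate}
\item A system of $d$ disjoint closed surfaces.  Cutting along them
  produces $2d$ boundary surfaces, which we call \emph{sides}.  We
  arrange that the union of \emph{any} $d$ sides has least complexity
  in its homology class.

\item An integer cocycle, which serves as a time coordinate.  We
  arrange that a path which goes far into the future and comes back
  can be pushed into any $d$ prescribed sides, apart from pieces which
  stay close to the initial time.
\end{enumerate}

The second property is proposition~\ref{prop:push}.  It shows that a
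failure of a flat field along such a path is always visible on more
than half of the sides.

\subsection{Cutting the manifold} \label{sec:cut}

\subsubsection{Covers modeled on graphs}

Let $M_0$ be the compact manifold obtained by removing the cusps, if
there are any, from the hyperbolic manifold given by
theorem~\ref{thm:AW}.  Let $\rho : \pi_1(M_0) \to F_2$ be onto.

After passing to a finite cover, we may assume that $\rho$ kills the
groups of all boundary tori.  Indeed, their nontrivial images are
cyclic groups $\langle g_1 \rangle, \ldots, \langle g_l \rangle$.
Choose a finite quotient of $F_2$, of order $n$ say, in which each
$g_i$ has order greater than $l$.  Its kernel $F'$ has rank $n+1$, and
the intersections of $F'$ with the conjugates of the $\langle g_i
\rangle$ form fewer than $n$ conjugacy classes in $F'$.  Killing them
leaves a group with at least two more generators than relators.  Such
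a group has a subgroup of finite index which maps onto $F_2$
\cite{BP}, and we pass to the preimage of that subgroup.

Realize $\rho$ by a Lipschitz map $f$ from $M_0$ to the rose with two
petals, sending the base point and a neighbourhood of $\partial M_0$
to the vertex.  Each connected covering graph $\calG$ of the rose
pulls back to a connected cover $M_\calG$ of $M_0$, with a proper map
$f : M_\calG \to \calG$.  The boundary of $M_\calG$ consists of tori.

In section~\ref{sec:cut}, unless stated otherwise, chains are finite,
have coefficients in $\bfZ/2$, and are taken relative to these tori.
A closed orientable embedded surface is \emph{reduced} if its
components are incompressible and of genus at least two.  Each closed
orientable embedded surface in $M_\calG$ is homologous to a reduced
one of no greater complexity.  To see this, compress as long as
possible, and then discard the spheres, which are null-homotopic, and
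the tori, which are homotopic into the boundary.

Let $\calT$ be the tree covering the rose, and $e_0$ one of its edges.
The preimage in $M_\calT$ of a regular point of $e_0$ is a closed
surface.  Any closed embedded surface homologous to it is the frontier
of a region which agrees, outside a compact set, with the preimage of
one half of $\calT \setminus e_0$.  Such a surface is therefore
orientable and nonempty.  Among these surfaces choose a reduced one
$\Sigma^\ast$ of least complexity, and put
\[
  \kappa = \chi_-(\Sigma^\ast) > 0 .
\]
It need not be connected.  We triangulate $M_0$ so that the image of
$\Sigma^\ast$ is a subcomplex, and lift this triangulation to all
covers.

\begin{lemma} \label{lem:bounded}
  For each $g$ there is a constant $k$, independent of $\calG$, with
  the following property.  Each closed connected incompressible
  orientable surface in $M_\calG$, of genus between $2$ and $g$, is
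  homotopic to a cellular map into a connected subcomplex with at most
  $k$ cells.
\end{lemma}
\begin{mproof}
This is Thurston's bounded diameter argument.  Restore the cusps, and
extend $f$ by a constant on each of them.  The surface is homotopic to
a pleated surface \cite[Ch.~8]{Thurston}, which is a $1$-Lipschitz map
for some hyperbolic metric on its domain.  Fix a small $\varepsilon >
0$ such that the $\varepsilon$-thin part of the complete manifold
containing $M_0$ lies in the cusps.  By incompressibility, each
component of the thin part of the surface is mapped into a cusp, hence
to a single vertex of $\calG$.  The number of these components is
bounded in terms of $g$, and so is the number of $\varepsilon$-discs
needed to cover the thick part.  The image in $\calG$ is connected,
and thus has bounded diameter.  It remains to push the cusps back onto
the boundary and apply cellular approximation.
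\end{mproof}

\subsubsection{The manifold $N$}

In the graph $\calG_q$ choose $d$ edges $e_1, \ldots, e_d$ with the
same label as $e_0$, whose mutual distances tend to infinity with $q$.
A ball of fixed radius around $e_j$ is a tree when $q$ is large.
Hence $M = M_{\calG_q}$ contains disjoint incompressible copies
$\Sigma_1, \ldots, \Sigma_d$ of $\Sigma^\ast$, one near each $e_j$.

Let $N$ be obtained by cutting $M$ along these surfaces.  Each
$\Sigma_j$ gives two \emph{sides} $\Sigma_{j,+}$ and $\Sigma_{j,-}$ in
$\partial N$.  We write $\alpha = (j,\pm)$ for the index of a side.  A
\emph{half} is a set $B$ of $d$ of these $2d$ indices; $B^c$ is its
complement, and $\Sigma_B$ is the union of the sides in $B$.  Note
that $B$ may contain both sides of the same surface.

It is convenient to place $N$ inside a cover of $M_0$.  Delete $e_1,
\ldots, e_d$ from $\calG_q$, call the remaining graph the \emph{core},
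and attach a branch of $\calT$ at each of the $2d$ loose ends, so as
to obtain a covering graph $\calG^\circ$ of the rose.  Its girth is at
least that of $\calG_q$, and the mutual distances of its $2d$ branches
tend to infinity with $q$.  Near the first edge of each branch,
$M^\circ = M_{\calG^\circ}$ contains a copy of $\Sigma^\ast$, which
cuts off the ends lying over that branch.  What remains after removing
these $2d$ regions is a copy of $N$.

In the next two proofs, ``bounded'' means bounded independently of
$q$.

\begin{lemma} \label{lem:chain}
  Let $w$ be a 3-chain in $M^\circ$ whose boundary has a bounded number
  of triangles.  Then $w$ or $w + N$ has a bounded number of
  tetrahedra.
\end{lemma}
\begin{mproof}
The lifts $\Delta_v$ of a tetrahedron at the base point of $M_0$ are
indexed by the vertices $v$ of $\calG^\circ$.  Since $\rho$ is onto,
there are closed galleries of tetrahedra in $M_0$ representing the two
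generators of $F_2$.  Their lifts join $\Delta_v$ to $\Delta_{v'}$
whenever $v$ and $v'$ are adjacent.  By lifting finitely many further
galleries, we join each tetrahedron to some $\Delta_v$.  Each triangle
is crossed by a bounded number of all these galleries.  It follows
that the finite set
\[
  D(w) = \{ v : \Delta_v \text{ occurs in } w \}
\]
has a bounded number of boundary edges in $\calG^\circ$, and that $w$
has bounded size if $D(w)$ does.  The same applies to $w + N$.

A finite subset of a 4-regular tree has no more vertices than boundary
edges, so $D(w)$ has a bounded number of vertices in the branches.
Restoring $e_1, \ldots, e_d$ adds at most $d$ boundary edges to its
part in the core.  By expansion of $\calG_q$, this part or its
complement in the core has bounded size.  As $D(N)$ differs from the
core in a bounded number of vertices, one of $D(w)$ and $D(w+N)$ has
bounded size.
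\end{mproof}

\begin{prop} \label{prop:minimal}
  If $q$ is large enough, then for each half $B$, each closed
  orientable embedded surface in $M^\circ$ which is homologous to
  $\Sigma_B$ has complexity at least $d\kappa = \chi_-(\Sigma_B)$.
\end{prop}
\begin{mproof}
Suppose that $S$ is such a surface with $\chi_-(S) < d\kappa$.  We may
assume that it is reduced.  Its components $S_i$ are then bounded in
number and in genus.  By lemma~\ref{lem:bounded}, each $S_i$ is
homotopic to a cellular map $S_i'$ into a connected subcomplex $L_i$
of bounded size.  Choose a 3-chain $w$ with
\begin{equation} \label{eq:bounds}
  \partial w = \Sigma_B + \sum_i S_i' .
\end{equation}
This identity also holds with $w + N$ and $B^c$ in place of $w$ and
$B$.  By lemma~\ref{lem:chain}, we may therefore assume that $w$ has
bounded size.

Let $L$ be the union of the support of $w$, the complexes $L_i$, and,
for each $\alpha \in B$, a connected subcomplex of bounded size
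containing $\Sigma_\alpha$.  Let $L^\alpha$ be the component of $L$
which contains $\Sigma_\alpha$.  Its image in $\calG^\circ$ has
bounded diameter.  For large $q$, the $d$ components $L^\alpha$ are
thus distinct, and each lies over a subtree of $\calG^\circ$.

Consequently $L^\alpha$ lifts to $M_\calT$, and the lift takes
$\Sigma_\alpha$ to a translate of $\Sigma^\ast$.  Restricting
(\ref{eq:bounds}) to $L^\alpha$ shows that this translate is
homologous to the sum of the lifts of those $S_i'$ for which $L_i
\subset L^\alpha$.  By lifting the homotopies, we replace these by
lifts of the corresponding $S_i$.  The latter are embedded and
pairwise disjoint, because the $S_i$ are.  The choice of $\Sigma^\ast$
now gives
\[
  \sum_{L_i \subset L^\alpha} \chi_-(S_i) \ge \kappa .
\]
Summing over $\alpha \in B$, we find $\chi_-(S) \ge d\kappa$, a
contradiction.
\end{mproof}

We fix such a $q$ and put $G = \pi_1(M)$.  Let $\tilde{N}$ be the
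universal cover of $M$, cut along the preimages of the $\Sigma_j$.  It
is a disconnected cover of $N$ with deck group $G$.  The preimage of
$\Sigma_B$ in it is denoted by $\tilde{\Sigma}_B$.

\begin{corollary} \label{cor:acyclic}
  Each component of $N$ meets each side.  For each half $B$, the
  $\ell^2$-Betti numbers of the complex of $\bfQ G$-modules
  $C_\ast(\tilde{N}, \tilde{\Sigma}_B; \bfQ)$ vanish.
\end{corollary}
\begin{mproof}
Consider an oriented embedded surface in $N$, with boundary in the
tori $\partial M$, representing the class of $\Sigma_B$ in
$H_2(N,\partial M;\bfZ)$.  Its boundary is null-homologous in each
torus.  Attaching innermost discs and annuli, and pushing them
inwards, makes it closed without increasing its complexity.  By
proposition~\ref{prop:minimal}, $\Sigma_B$ thus has least complexity
in its class, and so does $\Sigma_{B^c}$.

Let $N_0$ be a component of $N$.  The surfaces $\Sigma_B \cap N_0$ and
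$\Sigma_{B^c} \cap N_0$ have least complexity in their classes, which
agree up to sign.  Their complexities are therefore equal.  Since this
holds for every half, exchanging an element of $B$ with one of $B^c$
shows that $\chi_-(\Sigma_\alpha \cap N_0)$ does not depend on
$\alpha$.  It is positive for some $\alpha$, since $M$ is connected,
and this proves the first assertion.

The cutting surfaces are incompressible.  Hence $N_0$ is irreducible,
its boundary is incompressible, and $\pi_1(N_0)$ is an infinite
subgroup of $G$.  Theorem~\ref{thm:Herrmann} applies to the pair $(N_0,
\Sigma_B \cap N_0)$.  The second assertion follows, because
$\ell^2$-Betti numbers are preserved by induction from a subgroup.
\end{mproof}

\subsection{The time function}

Choose an essential loop in each component of each $\Sigma_j$.  If $g
\in G$ is represented by such a loop, then $g$ has infinite order, and
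the complex $\bfQ G \xrightarrow{\,g-1\,} \bfQ G$ has vanishing
$\ell^2$-Betti numbers.  We apply theorem~\ref{thm:Kielak} to the
direct sum of these complexes and of the complexes $C_\ast(\tilde{N},
\tilde{\Sigma}_B;\bfQ)$, taken over all halves $B$.  This gives a
subgroup $H \subset G$ of finite index and a single homomorphism $\phi
: H \to \bfZ$ for which all summands become acyclic over
$\widehat{\bfQ H}$.

Let $M'$ be the cover of $M$ with group $H$.  Primes will also denote
the corresponding covers $N'$, $\Sigma_j'$, $\Sigma'_\alpha$ and
$\Sigma_B'$.

The class $\phi$ is nonzero on each component of each $\Sigma_j'$.
Indeed, such a component contains a connected cover of one of the
chosen loops.  If this cover represents $g' \in H$, then
$\widehat{\bfQ H} \xrightarrow{\,g'-1\,} \widehat{\bfQ H}$ is a direct
summand of our acyclic complex, so $g' - 1$ is invertible.  This
excludes $\phi(g') = 0$, as one sees by mapping $\widehat{\bfQ H}$ to
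a ring of Laurent series by means of $\phi$.

Choose a continuous function $\theta$ on the universal cover of $M'$
with $\theta(gx) = \theta(x) + \phi(g)$ for $g \in H$.  Subdivide the
triangulation until $\theta$ varies by less than $1$ on each simplex;
this does not affect acyclicity.  The \emph{height} of a vertex $v$ is
$\lfloor \theta(v) \rfloor$, and the height of a simplex is the
largest height of its vertices.  Differences of heights define a
cocycle $c$ on $M'$, which represents $\phi$ and takes values in
$\{-1,0,1\}$.

Our mesh $K$ is obtained from $N'$ by inserting a \emph{collar}
$\Sigma_j' \times [0,1]$, with its product cell structure, between
$\Sigma'_{j,+}$ and $\Sigma'_{j,-}$ for each $j$.  It is homeomorphic
to $M'$, so $\pi_1(K) = H$ has finite index in $\Gamma$.  Its edges
are those of $N'$, together with the \emph{crossing edges} $\{v\}
\times [0,1]$.

\begin{definition}
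  The \emph{levels} of an edge path in $N'$ are the partial sums of
  $c$ along it, starting with $0$.  An \emph{arch} is an edge path in
  $N'$ whose levels are nonnegative and whose last level is $0$.  Its
  \emph{height} is its largest level.
\end{definition}

An arch need not be closed.  The next proof is a relative version of
the argument of Sikorav \cite{Sikorav} which links Novikov homology to
the invariant of Bieri, Neumann and Strebel \cite{BNS}.

\begin{prop} \label{prop:push}
  There is an integer $b \ge 0$ with the following property.  Let $B$
  be a half and $\gamma$ an arch of height $h$.  Then $\gamma$ is
  homotopic in $K$, relative to its endpoints, to an arch $\gamma'$ of
  height at most $h + b$, in which each edge reaching a level greater
  than $b$ lies in $\Sigma_B'$.
\end{prop}
\begin{mproof}
The complex $\widehat{\bfQ H} \otimes_{\bfQ H} C_\ast(\tilde{N},
\tilde{\Sigma}_B;\bfQ)$ consists of the possibly infinite relative
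chains with finitely many simplices above each height.  It is free and
acyclic, so it has a $\widehat{\bfQ H}$-linear contraction $\eta$.
There are finitely many $H$-orbits of simplices, and hence $\eta$
raises heights by at most a constant $b \ge 0$.  We take the same $b$
for all halves.

Lift $\gamma$ to $\tilde{N}$, and measure heights from its initial
point.  Modulo $\tilde{\Sigma}_B$ we have
\[
  \gamma = \partial(\eta\gamma) + \eta(\partial\gamma).
\]
The simplices of $\eta\gamma$ have height at most $h + b$, and those
of $\eta(\partial\gamma)$ at most $b$.  Let $\omega$ be the finite sum
of the terms of $\eta\gamma$ of height greater than $b$, regarded as
an absolute chain.  An edge of height greater than $b$ lies only in
triangles of height greater than $b$.  Therefore each such edge
occurring in the absolute chain $\gamma - \partial\omega$ lies in
$\tilde{\Sigma}_B$.

The vertices of a triangle differ in height by at most one, so all
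vertices in the support of $\gamma - \partial\omega$ have heights
between $0$ and $h + b$.  This chain has the same boundary as
$\gamma$.  Hence the endpoints of $\gamma$ either coincide or lie in
the same component of its support.  Join them by the constant path in
the first case, and by a path in the support in the second.  The
projection $\gamma'$ of this path is homotopic to $\gamma$, since
$\tilde{N}$ lies in the universal cover of $K$.
\end{mproof}

\section{Almost flat fields without a correction}

We now write down an almost flat sequence on $K$ and examine what the
flatness equations would require of a correction.  It will turn out
that the correction has to imitate an exact action of $F_d \times
\bfZ$ for all positive times.

\subsection{The fields $\sigma_p$} \label{sec:sigma}

The permutations below follow the construction in \cite{Ioana}.  Let
$p$ be a large prime, $X = SL_2(\bfF_p)$, and $\mu$ the uniform
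probability measure on $X$.  Let $z$ be right multiplication by
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.  All its
orbits have length $p$.

Since the graphs $\calG_p$ are expanders, a fixed power of the lazy
random walk on them has norm at most $1/8$ on functions of mean zero.
This power is the average over a fixed list of elements of
$SL_2(\bfZ)$, with repetitions.  We may assume that the list has at
least seven entries, and we let $d - 1$ be its length.  Thus $d \ge 8$
is an absolute constant.  We obtain left translations $s_1, \ldots,
s_{d-1}$ of $X$, commuting with $z$, such that
\begin{equation} \label{eq:gap}
  \Big\| \frac{1}{d-1} \sum_{j<d} u \circ s_j \Big\|
  \le \frac18 \|u\|
  \qquad \text{for all } u \in L^2(X,\mu) \text{ of mean zero}.
\end{equation}
Taking adjoints gives the same bound for their inverses.

To define $s_d$, number each orbit of $z$ as $0, \ldots, p-1$, with
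$z$ acting by addition of $1$, and put $a = (p-1)/2$.  On each orbit
let $s_d$ be the cycle $(0\ 1\ \cdots\ a{-}1)$.  Then $s_d z$ and $z
s_d$ differ at no more than three points of each orbit, whereas $s_d
z^a$ and $z^a s_d$ differ at each of $0, \ldots, a-2$.  Hence
\begin{equation} \label{eq:defect}
  \mu\{ s_d z \ne z s_d \} \le \frac3p, \qquad
  \mu\{ s_d z^a \ne z^a s_d \} \ge \frac{p-3}{2p}.
\end{equation}

Put $s_{j,+} = s_j$ and $s_{j,-} = s_j^{-1}$.  The field $\sigma =
\sigma_p$ on $K$ has fibre $X$ at each vertex, and is given by
\[
  \sigma(e) =
  \begin{cases}
    z^{c(e)} & \text{if $e$ is an edge of $N'$,} \\
    s_\alpha & \text{if $e$ is a crossing edge starting on $\Sigma'_\alpha$.}
  \end{cases}
\]
It is flat on the triangles of $N'$, because $c$ is a cocycle.  Around
a square of the $j$th collar it gives a commutator of $s_j$ with $1$,
$z$ or $z^{-1}$.  By (\ref{eq:defect}), the sequence $\sigma_p$ is
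almost flat.

For the rest of this section we assume that it has a correction $\tau
= \tau_p$.  The mesh is fixed, and $o(1)$ refers to $p \to \infty$.

\subsection{Propagation of errors}

The field $\sigma$ is the identity along each arch.  For $x \in X$, let
\[
  T(x) = \text{the least height of an arch $\gamma$ with }
  \tau(\gamma)x \ne x ,
\]
with $T(x) = \infty$ if there is no such arch.  This makes sense
because $X$ is contained in each fibre of $\tau$.  Call $x$
\emph{good} if $\tau(e)$ and $\sigma(e)$ agree at $z^i x$ for all
oriented edges $e$ and all $0 \le i \le b+1$.  The set of points which
are not good has measure $\beta = o(1)$.

\begin{prop} \label{prop:majority}
  If $x$ is good and $T(x) < \infty$, then more than $d$ of the $2d$
  indices $\alpha$ satisfy $T(s_\alpha z^{b+1} x) < T(x)$.
\end{prop}
\begin{mproof}
It suffices to find such an index in each half $B$.  Take an arch
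$\gamma$ of height $T(x)$ with $\tau(\gamma)x \ne x$, and let
$\gamma'$ be given by proposition~\ref{prop:push}.  As $\tau$ is flat,
$\tau(\gamma')x \ne x$.

Consider the maximal subpaths of $\gamma'$ whose levels are at least
$b+1$.  Each is, in its own right, an arch of height at most $T(x) -
1$, and lies in a single side $\Sigma'_\alpha$ with $\alpha \in B$.
The remaining edges of $\gamma'$ have levels between $0$ and $b+1$.
Put $y = z^{b+1}x$.  If all these subpaths carried $y$ to $y$, then,
$x$ being good, $\gamma'$ would carry $x$ to $x$.  Thus one of them,
say $\delta \subset \Sigma'_\alpha$, has $\tau(\delta)y \ne y$.

Let $\delta'$ be the parallel arch on the other side of the collar,
and let $e$ and $e'$ be the crossing edges leaving the first and last
vertices of $\delta$.  Flatness gives
\[
  \tau(\delta')\,\tau(e) = \tau(e')\,\tau(\delta).
\]
Both $\tau(e)$ and $\tau(e')$ send $y$ to $s_\alpha y$, and $\tau(e')$
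is injective.  Hence $\tau(\delta')s_\alpha y \ne s_\alpha y$, which
shows that $T(s_\alpha y) \le T(x) - 1$.
\end{mproof}

On a good expander, a majority rule of this kind cannot sustain a
small set of errors.  The estimate is the one familiar from the
decoding of expander codes \cite{SS}.

\begin{corollary} \label{cor:regular}
  We have $\mu\{ T < \infty \} = o(1)$.
\end{corollary}
\begin{mproof}
Let $\calP u = \frac{1}{2d}\sum_\alpha u \circ s_\alpha$.  By
(\ref{eq:gap}), its norm on functions of mean zero is at most $1/8 +
1/d \le 1/4$.  If $W \subset X$ has measure at most $1/16$, then
\[
  \mu\{ \calP 1_W > 1/2 \} \le 4 \|\calP 1_W\|^2
  \le 4\mu(W)^2 + \tfrac14 \mu(W) \le \tfrac12 \mu(W).
\]
Put $W_h = \{T \le h\}$, so that $W_{-1}$ is empty.  By
proposition~\ref{prop:majority}, each good point $x \in W_{h+1}$
satisfies $\calP 1_{W_h}(z^{b+1}x) > 1/2$.  Therefore
\[
  \mu(W_{h+1}) \le \beta + \tfrac12 \mu(W_h)
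  \qquad \text{whenever } \mu(W_h) \le 1/16 .
\]
Once $\beta \le 1/32$, induction gives $\mu(W_h) \le 2\beta$ for all
$h$.
\end{mproof}

\subsection{Long times}

Each component of $N'$ meets each side, by
corollary~\ref{cor:acyclic}, and $\phi$ is nonzero on each component
of each side.  After taking powers, we can thus choose an integer $m >
0$ and, at each vertex $v$, a loop $\ell_v$ in $N'$ along which $c$
has sum $m$.  If $v$ lies on a side, we choose $\ell_v$ within that
side, and we use parallel loops at the two ends of a crossing edge.
Put $Z_v = \tau(\ell_v)$.  It agrees with $z^m$ on $X$, outside a set
of measure $o(1)$.

In what follows $k$ ranges over all nonnegative integers.  A set
depending on $k$ is \emph{negligible} if its measure is $o(1)$
uniformly in $k$.  We write $U \approx U'$ if the symmetric difference
of $U$ and $U'$ is negligible.

\begin{lemma} \label{lem:commute}
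  Let $e$ be an edge of $K$ from $v$ to $v'$.  For all $x \in X$
  outside a negligible set,
  \[
    \tau(e) Z_v^k x = Z_{v'}^k \tau(e) x .
  \]
\end{lemma}
\begin{mproof}
For a crossing edge this holds everywhere, by flatness.  If $e$ lies
in $N'$, follow $\ell_v^k$, $e$, $\ell_{v'}^{-k}$ and $e^{-1}$ in this
order.  The resulting loop ends at level $0$, and its levels are at
least $-r$, for a constant $r$ independent of $k$.  It is therefore a
concatenation of arches starting at level $0$ and of edges with levels
between $-r$ and $0$.  It fixes $x$ as soon as $T(x) = \infty$ and
$\tau$ agrees with $\sigma$, on all edges, at the points $z^i x$ with
$-r \le i \le 0$.  Corollary~\ref{cor:regular} completes the proof.
\end{mproof}

We can now carry out the expansion argument which underlies the
treatment of direct products in \cite{Ioana}.

\begin{prop} \label{prop:long}
  For each vertex $v$, the set $P_v^k = \{ x \in X : Z_v^k x = z^{mk}x
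  \}$ has negligible complement.
\end{prop}
\begin{mproof}
Let $e$ be an edge from $v$ to $v'$.  Outside a negligible set of
points $x$, the maps $\tau(e)$ and $\sigma(e)$ agree both at $x$ and
at $z^{mk}x$.  Lemma~\ref{lem:commute} then gives
\begin{equation} \label{eq:transport}
  Z_{v'}^k\,\sigma(e)x = \sigma(e)\,z^{mk}x
  \qquad \text{for $x \in P_v^k$ outside a negligible set.}
\end{equation}
Unless $e$ crosses the last collar, $\sigma(e)$ commutes with $z$.
Applying (\ref{eq:transport}) to $e$ and $e^{-1}$, we get
\begin{equation} \label{eq:invariant}
  \sigma(e) P_v^k \approx P_{v'}^k
\end{equation}
for all such edges.  Going around $\ell_v$ shows that $z^m P_v^k
\approx P_v^k$.  Hence the sets
\[
  Q_v^k = \bigcap_{i=0}^{m-1} z^i P_v^k
\]
satisfy $zQ_v^k \approx Q_v^k$.  By (\ref{eq:invariant}) again, $Q_v^k
\approx Q_{v'}^k$ whenever $v$ and $v'$ lie in the same component of
$N'$.

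Let $Q^k$ be the intersection of all the $Q_v^k$.  Each component of
$N'$ meets each side, so for $j < d$ we find
\[
  s_j Q^k \approx \bigcap_{v \in \Sigma'_{j,+}} s_j Q_v^k
  \approx \bigcap_{v \in \Sigma'_{j,-}} Q_v^k \approx Q^k .
\]
Apply (\ref{eq:gap}) to $1_{Q^k} - \mu(Q^k)$.  It follows that
$\mu(Q^k)(1 - \mu(Q^k)) = o(1)$, so that $\mu(Q^k)$ is within $o(1)$
of $0$ or of $1$, uniformly in $k$.

On the other hand, a point $x \in P_v^k$ lies in $P_v^{k+1}$ unless
$Z_v$ and $z^m$ differ at $z^{mk}x$.  Thus $\mu(Q^{k+1}) \ge \mu(Q^k)
- o(1)$, again uniformly in $k$.  For large $p$, the measure cannot
pass from near $1$ to near $0$ in one step.  Since $Q^0 = X$, we
conclude that $\mu(Q^k) = 1 - o(1)$ uniformly in $k$.
\end{mproof}

Finally, let $e$ be a crossing edge with $\sigma(e) = s_d$.  By
proposition~\ref{prop:long}, we have $x \in P_v^k$ and $s_d x \in
P_{v'}^k$ outside a negligible set.  Equation (\ref{eq:transport})
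then reads
\[
  z^{mk} s_d\, x = s_d\, z^{mk} x .
\]
For $p > m$ we can choose $k$ with $mk \equiv a \pmod p$, and this
contradicts (\ref{eq:defect}).  The almost flat sequence $\sigma_p$
therefore has no correction.  As $\pi_1(K)$ has finite index in the
finitely presented group $\Gamma$, proposition~\ref{prop:transfer}
yields our main result.

\begin{theorem} \label{thm:main}
  No lattice in $\Isom(\bfH^3)$ is very flexibly stable in
  permutations.  In particular, the fundamental group of a complete
  hyperbolic 3-manifold of finite volume is neither stable nor
  flexibly stable in permutations.
\end{theorem}

\begin{remark}
  We never used that the fibres of $\tau$ are finite.  The almost
  actions constructed here cannot be approximated by actions on
  infinite sets either.
\end{remark}

\section{Examples}

\subsection{Knot groups and Bianchi groups}

Theorem~\ref{thm:main} applies to the group of each hyperbolic knot or
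link.  For the figure-eight knot it is a statement about the single
equation
\[
  w\,x = y\,w, \qquad \text{where } w = x^{-1}y\,x\,y^{-1}.
\]
There are pairs of permutations which satisfy it at a proportion of
points tending to one, and which cannot be turned into exact solutions
by changing a proportion of their values tending to zero and adding
new points.

The theorem also applies to the Bianchi groups $PSL_2(\mathcal{O})$,
where $\mathcal{O}$ is the ring of integers of an imaginary quadratic
field.  By contrast, $PSL_2(\bfZ)$ is a free product of finite groups,
and is therefore stable \cite{GR}.

\subsection{Lattices in higher dimensions}

An arithmetic lattice in $\Isom(\bfH^n)$ is of \emph{simplest type} if
it is defined by a quadratic form over a totally real number field.
This includes $SO(n,1;\bfZ)$, and all arithmetic lattices when $n$ is
even.

\begin{corollary}
  For $n \ge 3$, no arithmetic lattice of simplest type in
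  $\Isom(\bfH^n)$ is very flexibly stable in permutations.
\end{corollary}
\begin{mproof}
By proposition~\ref{prop:transfer}, we may assume that the lattice is
torsion-free.  Diagonalize the form and keep four variables on which
it has signature $(3,1)$.  This gives a geometrically finite subgroup
which acts as a lattice on a totally geodesic copy of $\bfH^3$.
Bergeron, Haglund and Wise \cite{BHW} proved that arithmetic lattices
of simplest type virtually retract onto their geometrically finite
subgroups.  Thus some subgroup of finite index retracts onto a lattice
in $\Isom(\bfH^3)$, and the result follows from
theorem~\ref{thm:main} and proposition~\ref{prop:transfer}.
\end{mproof}

\section{Conclusions and outlook}

The flexible stability of closed hyperbolic surfaces has no
counterpart in dimension three.  In our proof the difference between
the two dimensions appears in corollary~\ref{cor:acyclic}.  Half of
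the boundary of a 3-manifold can have the same Euler characteristic as
the manifold itself, and can then control a flat field in the
interior.  The boundary circles of a hyperbolic surface cannot do so.

Several questions are left open.  Our almost actions are induced from
almost actions which factor through $F_d \times \bfZ$, so they are not
sofic approximations of $\Gamma$.  We do not know whether each sofic
approximation of a hyperbolic 3-manifold group is close to an action.
Nor does the argument decide stability or flexible stability in the
Hilbert--Schmidt norm, where the very flexible version holds by
\cite{FW}.

Apart from theorem~\ref{thm:AW}, three-dimensional topology was needed
only for the cuts of section~\ref{sec:cut}.  It would be interesting
to find such cuts for other large RFRS groups with vanishing first
$\ell^2$-Betti number, beginning with hyperbolic free-by-cyclic
groups.

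\end{document}
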